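\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\CM}{\mathfrak M}
\newcommand{\PE}{\operatorname{PE}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\ve}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent\underline{#1}\ }
\numberwithin{equation}{section}

\title{\bf Summing instantons from A to G}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We write the five dimensional instanton partition function of pure supersymmetric Yang-Mills theory, for every simple gauge group, as an ordered product of explicit difference operators. No ADHM construction is used. We then prove a bilinear identity for it, and evaluate its integral over the gauge group, to all instanton orders, at a distinguished value of the coupling. The answer is an infinite product which does not depend on the group.
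\end{abstract}

\tableofcontents

\section{Introduction}

The low-energy action of $\mathcal N=2$ Yang-Mills theory is known exactly \cite{SW}, and it can be derived by counting instantons \cite{N,NO}. The counting is simplest in five dimensions. There the contribution of charge $k$ is the character $H_k(t;q,p)$ of the holomorphic functions on the moduli space of $k$ instantons. Here $t$ is a global gauge transformation, and $q=q_1$, $p=q_2$ rotate the two planes of $\bC^2$. The partition function is
\[
Z(\Lambda;q,p)=\sum_{k\ge0}\Lambda^kH_k(t;q,p).
\]

Nekrasov and Shadchin \cite{NS} expressed $H_k$ as a contour integral for $SU(N)$, $SO(N)$ and $Sp(N)$, and obtained the Seiberg-Witten curves from it. Their method needs the ADHM construction, so it does not reach the exceptional groups.

Much has been learned since. The geometry behind the integrals was studied by Choy \cite{Choy}. In four dimensions the prepotential was derived for all groups \cite{BE}, and the partition function was related to $W$-algebras in the simply-laced case \cite{BFNW}. In five dimensions $H_1$ is known for all groups \cite{BHM,KMST}, and $H_2$ was studied in \cite{HMR}. For general $k$ two prescriptions have been proposed: the blowup recursion \cite{KeSo}, proved for $SU(N)$ in \cite{NY}, and the monopole formula \cite{CFHM}. They produce the series term by term.

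In this paper we prove a product formula for $Z$ and use it to sum the series under the integral over the gauge group. For a long root $\beta$ let $T_\beta t^\lambda=q^{-(\beta,\lambda)}t^\lambda$, and for $m\in\bZ$ put
\begin{equation}\label{Mm}
M_m=1+\sum_{\beta\in\Delta_l}a_\beta\,\bigl(q^mt^{-m\beta}T_\beta-1\bigr),\qquad
a_\beta=\frac1{1-q^{-1}t^\beta}\prod_{\substack{\alpha\in\Delta\\(\alpha,\beta)>0}}\frac1{1-t^\alpha}.
\end{equation}
Let $E(y)=\sum_n y^n/(q;q)_n$, and let $h$ be the dual Coxeter number. The following hold for every simple group $G$.

\head{Theorem 1 (product formula).}
\begin{equation}\label{prod}
Z(\Lambda;q,p)=\cdots E(\Lambda p^2M_2)\,E(\Lambda pM_1)\,E(\Lambda M_0)\cdot1 .
\end{equation}

\head{Theorem 2 (bilinear identity).} For $0<|q|<1$, as series in $\Lambda$ and $p$,
\begin{equation}\label{bil}
\int_G dg\,\prod_{n\ge1}\det(1-q^n\Ad g)\;Z(\Lambda;q^{-1},p)\,Z\bigl((qp)^h\Lambda;q,p\bigr)=(q\Lambda;q)_\infty .
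\end{equation}

\head{Theorem 3 (sum rule).} For $|q|,|p|<1$,
\begin{equation}\label{sum}
\int_G dg\prod_{\substack{i,j\ge0\\(i,j)\ne(0,0)}}\det(1-q^ip^j\Ad g)\;\sum_{k\ge0}(qp)^{kh}H_k(g;q,p)=\prod_{i,j\ge1}\frac1{1-q^ip^j}.
\end{equation}

\medskip
Theorem 1 replaces the contour integrals by finite sums over sequences of long roots. Theorem 3 reduces at $p=0$ to a constant term identity of Macdonald \cite{Mac1}, and extends it to two variables with the instantons as correction terms. It implies that the superconformal index, at its first singularity in $\Lambda$, behaves as the index of one free hypermultiplet. To our knowledge these three statements are new for general $G$. For $SU(2)$, (\ref{sum}) can also be obtained formally by degenerating the duality wall equation proposed by Gaiotto and Kim \cite{GK}.

Several ingredients come from earlier work. The operator $M_0$ is a degeneration of Macdonald's quasi-minuscule operator \cite{Mac2}. Its relatives $M_m$ are of the kind used by Di Francesco and Kedem to solve quantum $Q$-systems \cite{DFK}. The sums (\ref{J}) below are fermionic formulae in the sense of \cite{FFJMM}. Braverman and Finkelberg \cite{BF} identified them with characters of zastava spaces in finite simply-laced type and in affine type $A$. Our way of computing such characters, by checking regularity in codimension one, is adapted from the theory of Coulomb branches \cite{BFN,NW}.

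The paper is organized as follows. Section \ref{def} collects the facts about $H_k$ that we need. In section \ref{ops} we study a product of difference operators, and in section \ref{trace} we identify it with $Z$. Section \ref{summ} contains the proofs of Theorems 2 and 3. In section \ref{check} we take the four dimensional limit and compare with known expressions. One lemma is proved in the appendix.

\subsection{Notations and conventions}

\begin{itemize}
\item $G$ is simple and simply connected, of rank $r$. The integral $\int_Gdg$ is the normalized Haar integral over the compact form.
\item $\Delta$, $\Delta^+$, $\Delta_l$ are the sets of all, positive and long roots, $W$ is the Weyl group, and $\theta$ is the highest root, with $(\theta,\theta)=2$. Coroots are $\alpha^\vee=d_\alpha\alpha$, where $d_\alpha=1$ for long roots and $d_\alpha=d\in\{2,3\}$ for short ones.
\item The affine simple roots are $\alpha_0=\delta-\theta,\alpha_1,\dots,\alpha_r$. We write $d_i=d_{\alpha_i}$, and $s_i$ for the reflections. The scalar product is positive semi-definite on their span, with kernel spanned by $\delta$.
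\item $\chi_\lambda$ are the irreducible characters, $\chi=\chi_\theta$, and $f^*(t)=f(t^{-1})$.
\item $(y;q)_n=\prod_{j=0}^{n-1}(1-q^jy)$, so that $E(y)=1/(y;q)_\infty$ for $|q|<1$. The plethystic exponential is $\PE[f]=\exp\sum_{n\ge1}f(t^n,q^n,p^n)/n$.
\end{itemize}

\section{The partition function}\label{def}

Let $(u,v)$ be coordinates on $\bC^2\subset\bP^1\times\bP^1$, of weights $q$ and $p$. The moduli space $\CM_k$ parametrizes $G$-bundles with $c_2=k$, trivialized on the lines $u=\infty$ and $v=\infty$. It is smooth of dimension $2kh$ and carries a symplectic form $\omega$ of weight $qp$. As in \cite{NS}, $H_k$ is the character of $\bC[\CM_k]$.

By \cite{BFG}, $X_k=\operatorname{Spec}\bC[\CM_k]$ is the normalization of the Uhlenbeck space. That space is a cone, with strata $\CM_{k-n}\times\operatorname{Sym}^n\bC^2$. Hence $H_k$ is a rational function. It is symmetric in $q$ and $p$, and $H_k^*=H_k$ because of the Chevalley involution.

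We shall also need the relation
\begin{equation}\label{refl}
H_k(t;q^{-1},p^{-1})=(qp)^{kh}H_k(t;q,p).
\end{equation}
For $h\ge3$ the complement of $\CM_k$ in $X_k$ has codimension $2h-2\ge4$. Flenner's theorem \cite{Fl} says that in this situation a two-form on the smooth locus extends to any resolution. For $h=2$, that is for $SU(2)$, $\omega$ extends to the resolution by torsion free sheaves. So $X_k$ has symplectic singularities and is Gorenstein \cite{Be}. Its canonical module is generated by $\omega^{kh}$, and (\ref{refl}) is Stanley's reciprocity for Gorenstein rings \cite{St}.

\section{Difference operators}\label{ops}

\subsection{Ordered products}

Introduce monomials $z^\gamma$ and $x^\beta$, with exponents in the rational span of $\alpha_0,\dots,\alpha_r$, subject to
\[
x^\beta z^\gamma=q^{(\beta,\gamma)}z^\gamma x^\beta .
\]
We identify $z^\delta=p$ and $x^\delta=\Lambda$. For exponents in the span of $\Delta$ we identify $z^\gamma=t^\gamma$ and $x^{-\beta}=T_\beta$. Put $z_i=z^{\alpha_i}$ and $x_i=x^{\alpha_i^\vee}$, so that $x_0=\Lambda T_\theta$. We work with formal series in the $z_i$ and $x_i$. The formula
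\[
\sigma_\tau(z^\gamma x^\beta)=q^{\tau(\beta,\beta)/2}z^{\gamma+\tau\beta}x^\beta
\]
defines a group of automorphisms, which commute with the reflections $s_i$. We write $\sigma=\sigma_1$ and $M=M_0$. Then $\sigma^m(\Lambda M)=\Lambda p^mM_m$.

Let $x_{i,m}=\sigma_{m/d_i}(x_i)=q^mz_i^mx_i$, and call $m/d_i$ its slope. Elements of equal slope commute. Define
\[
U=\prod_{i=0}^r\prod_{m\ge1}E(x_{i,m}),
\]
with the slope decreasing from left to right. Let $U_\fin$ be the same product over $i\neq0$, and $U_i$ the product for a single $i$.

To expand $U$, fix $\nu=\sum n_i\alpha_i^\vee$ and take a set of points $a$, of which $n_i$ have colour $i$. Let $\alpha_a$ be the simple root of the colour of $a$. A \emph{flux} is a collection of integers $\mathbf m=(m_a)$. It is dominant if it decreases weakly in each colour. Put $\tau_a=m_a/d_{\alpha_a}$ and
\[
\kappa(\mathbf m)=\frac12\sum_{a,b}(\alpha_a^\vee,\alpha_b^\vee)\min(\tau_a,\tau_b).
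\]
For $\mathbf m\ge0$ this is $\frac12\int_0^\infty|\sum_{\tau_a>\tau}\alpha_a^\vee|^2d\tau$, which is non-negative. Moving every $x$ to the right gives
\begin{equation}\label{J}
U\prod_{i=0}^rE(x_i)=\sum_\nu J_\nu\,x^\nu,\qquad
J_\nu=\sum_{\mathbf m\ge0\ \mathrm{dominant}}\frac{q^{\kappa(\mathbf m)}z^{\sum m_a\alpha_a}}{(q)_{\mathbf m}} .
\end{equation}
Here $(q)_{\mathbf m}$ contains a factor $(q;q)_l$ for each block of $l$ points with the same colour and the same $m_a$.

\subsection{A model example}

Consider first a single colour $i$, and write $z=z_i$, $x=x_i$. We have $U_i=\sigma_{1/d_i}(U_iE(x))$. For the coefficients of $U_i=\sum B_n(z)x^n$ this reads $B_n=q^{n^2}z^n\sum_{l\le n}B_l/(q;q)_{n-l}$. By the finite form of the Durfee rectangle identity, the solution is
\[
B_n=\frac{q^{n^2}z^n}{(q;q)_n(qz;q)_n},\qquad\text{and}\qquad U_i\cdot1=\sum_nB_n=\frac1{(qz;q)_\infty}=:b_i .
\]
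Let $\xi=x^{-1/2}$ and $\eta=\sigma_{1/d_i}(\xi)=q^{1/4}z^{-1/2}\xi$. We claim that
\begin{equation}\label{D}
b_i^{-1}U_i\,\xi\,U_i^{-1}b_i=D:=\frac1{1-z}\,\xi+\frac1{1-z^{-1}}\,\xi^{-1},\qquad
b_i^{-1}U_i\,\eta\,U_i^{-1}b_i=\sigma_{1/d_i}(D).
\end{equation}
The first equation is equivalent to
\[
B_n(z)=B_n(z/q)-\frac{z}{(1-z)(1-qz)}B_{n-1}(qz),
\]
which follows by substitution. The second is obtained by applying $\sigma_{1/d_i}$ to the first, since $\xi$ commutes with $E(x)$.

Call an operator \emph{$i$-regular} if it lies in the algebra generated by the $\sigma_{n/d_i}(D)$, $n\in\bZ$, and by the monomials $z^\gamma x^\beta$ with $\gamma,\beta\perp\alpha_i$. Such operators are $s_i$-invariant finite difference operators, with coefficients rational in $z_i$. They preserve $s_i$-invariant Laurent polynomials, because $\sigma_{n/d_i}(D)$ acts on these by dividing an antisymmetric polynomial by $z^{1/2}-z^{-1/2}$.

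\subsection{Back to the general case}

Fix $i$. Take $j\ne i$ and $m\ge0$, and put $\tau=m/d_j$ and $n=\lfloor d_i\tau\rfloor$. The factors of $U_i$ of slope greater than $\tau$ form $\sigma_{n/d_i}(U_i)$. The operator
\[
Y_{j,m}=b_i^{-1}\,\sigma_{n/d_i}(U_i)\;x_{j,m}\;\sigma_{n/d_i}(U_i)^{-1}\,b_i
\]
is $i$-regular. Indeed, $\sigma_{-n/d_i}(x_{j,m})$ is a monomial orthogonal to $\alpha_i$ times $\xi^{c-e}\eta^e$, where
\[
c=-(\alpha_j^\vee,\alpha_i),\qquad e=c\,(d_i\tau-n)=-m(\alpha_j,\alpha_i^\vee)-nc .
\]
These are integers with $0\le e\le c$, so (\ref{D}) applies.

Now move all the factors of colour $i$ to the right. We get
\begin{equation}\label{V}
b_i^{-1}U=V\,b_i^{-1}U_i,\qquad V=\prod_{j\ne i,\ m\ge1}E(Y_{j,m}),
\end{equation}
and likewise for $U_\fin$ if $i\ne0$. As a series in the $z_j,x_j$ with $j\ne i$, the operator $V$ is termwise $i$-regular. This has two consequences.

\subsubsection*{The action on the constant function}

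Set $\Lambda=1$. By (\ref{V}), $b_i^{-1}U\cdot1=V\cdot1$ is $s_i$-invariant. The reflection $s_i$ permutes the positive real affine roots other than $\alpha_i$. Therefore the product of $U\cdot1$ with $\prod_\alpha(qz^\alpha;q)_\infty$, taken over all positive real affine roots, is invariant under every $s_i$.

This product is a power series in the $z_i$. In any orbit of its exponents, an element $\gamma$ of least height has $(\gamma,\alpha_i)\le0$ for all $i$. Then $(\gamma,\gamma)\le0$, so $\gamma\in\bZ\delta$. The same argument applies to $U_\fin$, where it leaves only $\gamma=0$. Thus
\begin{equation}\label{b}
U_\fin\cdot1=b:=\prod_{\alpha\in\Delta^+}\frac1{(qt^\alpha;q)_\infty},\qquad
b^{-1}U\cdot1\Big|_{\Lambda=1}=\PE\Bigl[\frac{p\,(q\chi+1)}{(1-q)(1-p)}+\varphi(q,p)\Bigr].
\end{equation}
Here $\varphi=\sum_{j\ge1}\varphi_j(q)p^j$ does not depend on $t$, and the $\varphi_j$ are rational. We shall see in section \ref{rule} that $\varphi=0$.

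\subsubsection*{The Macdonald operator}

Consider $M'=b^{-1}U_\fin T_\theta U_\fin^{-1}b$. For $i\neq0$, the version of (\ref{V}) for $U_\fin$ gives
\[
\Lambda M'=(b/b_i)^{-1}\,V\,Y_{0,0}\,V^{-1}\,(b/b_i).
\]
So $M'$ is $s_i$-invariant, termwise in the $z_j,x_j$ with $j\ne i$.

Only those $T_\beta$ for which $\theta-\beta$ is a sum of positive coroots can occur in $M'$, and the set of $\beta$ which do occur is $W$-stable. The only dominant elements of the coroot lattice below $\theta$ are $\theta$ and $0$. Hence $\beta\in\Delta_l\cup\{0\}$.

The coefficient of $T_\theta$ is $b^{-1}T_\theta(b)=a_\theta$. Applying simple reflections one at a time shows that the coefficient of $T_\beta$ is $a_\beta$ for every $\beta\in\Delta_l$. The last coefficient is fixed by $M'\cdot1=1$. So $M'=M$.

Finally, move the factors of $U_\fin$ to the right in $U$. Those of slope greater than $m$ form $\sigma^m(U_\fin)$, and they conjugate $x_{0,m}$ into $b\,\sigma^m(\Lambda M)\,b^{-1}$. Therefore
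\begin{equation}\label{Uprod}
b^{-1}U\cdot1=\cdots E(\Lambda p^2M_2)\,E(\Lambda pM_1)\cdot1 .
\end{equation}

\head{Remark.} Each $M_m$ preserves $W$-invariant Laurent polynomials $f$. The simple poles of $M_mf$ at $t^\alpha=1$ cancel by $W$-invariance. At $t^\beta=q$ we have $q^{-\beta}t=s_\beta t$, so $q^mt^{-m\beta}T_\beta f-f$ vanishes there.

\section{Tracing over the instanton moduli space}\label{trace}

In place of the ADHM matrices we use abelian coordinates. They become available once the instanton is equipped with a flag along a line. We compute the character with the flag present, and then remove the flag.

\subsection{Bundles with a flag}

Let $\ell$ be the line $v=0$. For $\gamma$ in the coroot lattice put $\nu=k\delta+\gamma=\sum n_i\alpha_i^\vee$, so that $n_0=k$. Let $Y^\nu$ be the space of bundles from $\CM_k$ with a reduction to a Borel subgroup along $\ell$, of degree $\gamma$ and standard at $u=\infty$. This is the open zastava space, that is, the space of based maps of degree $\nu$ from $\bP^1$ to Kashiwara's affine flag scheme \cite{BFG}.

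A reduction is described by its Pl\"ucker sections $\psi_\lambda(u)$, one for each dominant weight $\lambda$. If these are allowed to vanish we speak of a quasi-reduction. Multiplying $\psi_\lambda$ by $(u-w)^{(\lambda,\alpha_i^\vee)}$ inserts a \emph{simple defect} of colour $i\ne0$ at $w$.

In the $i$-th fundamental representation of the affine algebra, a based map has a monic highest component $Q_i(u)$ of degree $n_i$, and a next component $R_i(u)$. Let $w_a$ be the roots of the $Q_i$, and $y_a$ the residues of $R_i/Q_i$ at them. Their weights are $q$ and $qz^{\alpha_a}$. We use three known facts.

\begin{enumerate}
\item[(Y1)] $Y^\nu$ is smooth, and its projection to the space of coloured divisors $\{w_a\}$ is flat \cite[\S2 and \S15]{BFG}.

\item[(Y2)] Over a divisor split into disjoint parts, $Y^\nu$ is the product of the spaces attached to the parts. The same holds for quasi-reductions \cite[\S2]{BFG}. This factorization preserves the polar parts of $R_i/Q_i$, hence the $y_a$ \cite[\S3]{BDF}. For one point the space is $\bC\times\bC^*$ with coordinates $w_a,y_a$, and $y_a=0$ is a simple defect.

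\item[(Y3)] For two points $a,b$ of different colours, the functions have a basis over $\bC[w_a,w_b]$ formed by
\[
y_a^{m_a}y_b^{m_b}(w_a-w_b)^{(\alpha_a^\vee,\alpha_b^\vee)\min(\tau_a,\tau_b)},\qquad m_a,m_b\in\bZ .
\]
See \cite[\S5]{BDF} and \cite[\S3]{NW}, and \cite{FR} for the affine $A_1$ diagram. For two points of the same colour the space consists of the rational functions $R_i/Q_i$ of degree two. With $\epsilon=w_a-w_b$, its ring is $\bC[w_a,w_b,y_a+y_b,\epsilon y_a]$ with $\epsilon^2y_ay_b$ inverted.
\end{enumerate}

\subsection{The character}

Write a regular function on $Y^\nu$ as $f=\sum_{\mathbf m}f_{\mathbf m}(w)y^{\mathbf m}$. Order the points by colour, and put
\[
c_{\mathbf m}=\prod_{a<b}(w_a-w_b)^{(\alpha_a^\vee,\alpha_b^\vee)\min(\tau_a,\tau_b)} .
\]
The weight of $c_{\mathbf m}y^{\mathbf m}$ is $q^{\kappa(\mathbf m)}z^{\sum m_a\alpha_a}$. We compare dominant fluxes by the dominance order in each colour. The following is proved in appendix \ref{app}.

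\head{Lemma.} (a) If $\mathbf m$ is maximal among the dominant fluxes in $f$, then $f_{\mathbf m}/c_{\mathbf m}$ is a polynomial invariant under the stabilizer of $\mathbf m$.

(b) If $\mathbf m\ge0$ is dominant, every such polynomial arises from a regular function whose other dominant fluxes are non-negative and lower than $\mathbf m$.

\medskip
Let $A^\nu$ be the ring of regular functions in which only non-negative fluxes occur. By the lemma, \emph{the character of $A^\nu$ is $J_\nu$}.

We also need a bound for negative fluxes. Split $\mathbf m=\mathbf m^+-\mathbf m^-$ into its positive and negative parts. Then
\begin{equation}\label{neg}
\kappa(\mathbf m)=\kappa(\mathbf m^+)+\kappa(\mathbf m^-)-\sum_a\tau_a^-(\alpha_a^\vee,\nu).
\end{equation}
The space $Y^{k\delta}$ is the open subset $\mathcal O\subset\CM_k$ of bundles trivial on $\ell$. For $\nu=k\delta$ the last term of (\ref{neg}) vanishes. So, by part (a), $\bC[\mathcal O]$ and $\bC[\CM_k]$ have only non-negative $q$-degrees. In particular $H_k$ is a power series in $q$ and $p$.

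\subsection{Removing the flag}

Let $\mathcal B$ be the group of series in $u^{-1}$ with values in the opposite Borel subgroup and with constant term $1$. Let $\mathcal B_n$ be its quotient modulo $u^{-n-1}$. The character of $\bC[\mathcal B]$ is $b/(q;q)_\infty^r$, and its elements of $q$-degree at most $n$ are functions on $\mathcal B_n$.

A bundle from $\CM_k$ is trivial on the vertical lines near $u=\infty$, so the framing at $v=\infty$ trivializes it near $u=\infty$. In this trivialization $u^{-(\lambda,\gamma)}\psi_\lambda=g(u)e_\lambda$ for a unique $g\in\mathcal B$, where $e_\lambda$ is the highest vector. This defines an equivariant map
\[
\Phi:\ Y^\nu\longrightarrow\CM_k\times\mathcal B,
\]
which extends to quasi-reductions. Take $\gamma=N\sum_{\alpha\in\Delta^+}\alpha^\vee$. We show that, for fixed $k$ and $n$ and for large $N$, \emph{$\Phi^*$ identifies $\bC[\CM_k]\otimes\bC[\mathcal B]$ with $A^\nu$ in $q$-degrees up to $n$}.

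\head{The image lies in $A^\nu$.} A pull-back is regular at simple defects, so it has no negative $m_a$ of colour $i\ne0$. Suppose it has one of colour $0$. A flux higher than one with a negative entry also has a negative entry, so we may choose the offending flux to be maximal. By part (a) and (\ref{neg}), the $q$-degree is then at least $-(\alpha_0,\nu)=(\theta,\gamma)$. This exceeds $n$ for large $N$.

\head{Injectivity.} Fix a bundle $\mathcal E\in\CM_k$. It is trivial on $\ell\setminus\{0\}$, so any based map from $\ell$ to the flag variety of $G$ gives a reduction of $\mathcal E$. The two degrees differ by a bounded amount. Hence $\mathcal E$ has a reduction of some degree $\gamma'$ with $(\alpha,\gamma')\ge n$ for all $\alpha\in\Delta^+$.

The normal bundle of the corresponding section of the flag bundle is filtered by line bundles of degrees $(\alpha,\gamma')$. Its twist by $-(n+1)\infty$ therefore has no $H^1$. So the map from $Y^{k\delta+\gamma'}$ which records the bundle and the $n$-jet of the flag is smooth at this point. That jet is the unipotent part of $g$.

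Now add simple defects at generic points, to reach the degree $\gamma$. For large $N$ there are at least $n$ of each colour. Each multiplies $g$ by $(1-w/u)^{\alpha_i^\vee}$, so together they vary the torus part of $g$ submersively. We obtain a family $Y'$ of quasi-reductions of degree $\gamma$ such that
\begin{equation}\label{smooth}
Y'\longrightarrow\CM_k\times\mathcal B_n\quad\text{is smooth, and its image contains a point over }\mathcal E.
\end{equation}
By (Y2), the space of quasi-reductions is smooth along $Y'$, with $Y^\nu$ dense in it, and every $f\in A^\nu$ is regular there. Injectivity follows from (\ref{smooth}).

\head{Surjectivity.} For $k=0$, (\ref{J}) and (\ref{b}) bound the character of $A^\gamma$ by $b/(q;q)_\infty^r$. So injectivity implies surjectivity in this case.

For general $k$, take $f\in A^\nu$ of $q$-degree at most $n$. Over $\mathcal O$ the space $Y^\nu$ is $\mathcal O\times Y^\gamma$. Since $f$ has no pole at a generic simple defect, it lies in $\bC[\mathcal O]\otimes A^\gamma$. The $q$-degrees in $\bC[\mathcal O]$ are non-negative, so the case $k=0$ shows that $f$ comes from $\mathcal O\times\mathcal B_n$.

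Here $g$ is computed in the global trivialization on $\ell$. That differs from our trivialization by a $G$-valued series in $u^{-1}$ with constant term $1$, which acts by an automorphism of $\mathcal O\times\mathcal B_n$. Thus $f=\Phi^*F$ with $F$ regular on $\mathcal O\times\mathcal B_n$.

Apply (\ref{smooth}) with one $\mathcal E$ on each of the finitely many divisors in $\CM_k\setminus\mathcal O$. The pull-back of $F$ to $Y'$ is regular, so $F$ has no pole along any of them. Hence $F$ is regular on $\CM_k\times\mathcal B_n$, as required.

\medskip
We conclude that, coefficientwise,
\begin{equation}\label{lim}
\lim_{N\to\infty}J_{k\delta+\gamma}=H_k\,\frac b{(q;q)_\infty^r}.
\end{equation}
In (\ref{J}) this limit keeps $n_0=k$ and sends the other $n_i$ to infinity. It replaces $E(x_i)$, $i\ne0$, by $1/(q;q)_\infty$, and sets these $x_i$ to $1$ in $U$. Therefore
\begin{equation}\label{ZU}
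Z(\Lambda;q,p)=E(\Lambda)\;b^{-1}U\cdot1 .
\end{equation}
Since $M\cdot1=1$, equations (\ref{Uprod}) and (\ref{ZU}) prove Theorem 1.

\section{Summation of the instanton series}\label{summ}

\subsection{The bilinear identity}

Let $P=\sum_kP_k$ be the operator in (\ref{prod}), where $P_k$ has degree $k$ in $\Lambda$. It satisfies $P=\sigma(P)E(\Lambda M)$, that is,
\begin{equation}\label{rec}
(1-\sigma)P_k=\sum_{n=1}^k\sigma(P_{k-n})\frac{(\Lambda M)^n}{(q;q)_n},\qquad P_0=1 .
\end{equation}
The automorphism $\sigma$ multiplies $\Lambda^kT_\beta$ by $p^kq^{(\beta,\beta)/2}t^{-\beta}$. So (\ref{rec}) has a unique solution with rational coefficients, and it gives $\Lambda^kH_k=P_k\cdot1$ as a finite sum.

The product (\ref{prod}) is the expansion of this solution at $p=0$. The product
\begin{equation}\label{inf}
\cdots E(\Lambda p^{-2}M_{-2})^{-1}\,E(\Lambda p^{-1}M_{-1})^{-1}
\end{equation}
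satisfies the same equation. By uniqueness, it is the expansion of the same solution at $p=\infty$.

For $|s|<1$ write $\langle f\rangle_s=\int_Gdg\,f\prod_{n\ge1}\det(1-s^n\Ad g)$. Macdonald's identity \cite{Mac1} gives $\langle1\rangle_s=1$. For the moment take $|q|>1$, and pair invariant Laurent polynomials by $(f_1,f_2)=\langle f_1f_2^*\rangle_{1/q}$. Up to a constant factor this is the constant term of $\mu f_1f_2^*$, where $\mu=\prod_{\alpha\in\Delta}(t^\alpha;q^{-1})_\infty$. The functions
\[
\mu_\beta=\mu\,a_\beta=\prod_{\alpha\in\Delta}\bigl(q^{-\max((\alpha,\beta),0)}\,t^\alpha;q^{-1}\bigr)_\infty
\]
are holomorphic on the whole complex torus, and $T_\beta^{-1}\mu_\beta=\mu_{-\beta}=\mu_\beta^*$. Constant terms are unchanged by $T_\beta^{-1}$. Therefore
\[
\mu_\beta\,q^mt^{-m\beta}(T_\beta f_1)\,f_2^*\qquad\text{and}\qquad f_1\,\bigl(\mu_\beta\,q^{-m}t^{m\beta}T_\beta f_2\bigr)^*
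\]
have the same constant term. Summing over $\beta$ gives
\begin{equation}\label{adj}
(M_mf_1,f_2)=(f_1,M_{-m}f_2).
\end{equation}

By (\ref{inf}), the expansion of $Z(\Lambda;q,p^{-1})$ at $p=0$ is
\[
\cdots E(\Lambda p^2M_{-2})^{-1}E(\Lambda pM_{-1})^{-1}\cdot1 .
\]
By (\ref{adj}), the adjoint of this operator is $E(\Lambda pM_1)^{-1}E(\Lambda p^2M_2)^{-1}\cdots$. It cancels every factor of (\ref{prod}) except $E(\Lambda M)$. Since $Z^*=Z$, we get
\[
\bigl\langle Z(\Lambda;q,p)\,Z(\Lambda;q,p^{-1})\bigr\rangle_{1/q}=\bigl(E(\Lambda M)\cdot1,\,1\bigr)=\sum_k\frac{\Lambda^k}{(q;q)_k}.
\]
Now replace $q$ by $q^{-1}$. The right hand side becomes $(q\Lambda;q)_\infty$, and (\ref{refl}) turns the second factor into $Z((qp)^h\Lambda;q,p)$. This proves Theorem 2.

\subsection{The sum rule}\label{rule}

Put $\widehat Z=Z/E(\Lambda)=b^{-1}U\cdot1$. At each order in $p$ it is a polynomial in $\Lambda$. Dividing (\ref{bil}) by its right hand side gives
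\[
\bigl\langle\widehat Z(\Lambda;q^{-1},p)\,Z((qp)^h\Lambda;q,p)\bigr\rangle_q=1 .
\]
Here too each order in $p$ is polynomial in $\Lambda$, so we may set $\Lambda=1$. By (\ref{b}),
\[
\widehat Z(1;q^{-1},p)=\PE\Bigl[-\frac{p\,(\chi+q)}{(1-q)(1-p)}+\varphi(q^{-1},p)\Bigr].
\]
The term containing $\chi$ completes the weight of $\langle\ \rangle_q$ to the weight in (\ref{sum}). Hence the left hand side $S(q,p)$ of (\ref{sum}) is
\begin{equation}\label{S}
S=\PE\Bigl[\frac{qp}{(1-q)(1-p)}-\varphi(q^{-1},p)\Bigr].
\end{equation}
Also, (\ref{ZU}) shows that $H_k$ tends coefficientwise to
\begin{equation}\label{Hinf}
H_\infty=\frac{\widehat Z(1;q,p)}{(q;q)_\infty}=\PE\Bigl[\frac{qp\,\chi+1}{(1-q)(1-p)}-1+\varphi(q,p)\Bigr].
\end{equation}

It remains to show that $\varphi=0$. We use the integrality theorem of Kontsevich and Soibelman \cite[Theorem 9]{KS}, in the following case. Let $C$ be a symmetric integer matrix with even diagonal. Then
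\[
\sum_{\mathbf n\ge0}q^{\frac12\mathbf n\cdot C\mathbf n}\prod_\iota\frac{\zeta_\iota^{n_\iota}}{(q;q)_{n_\iota}}=\PE\Bigl[\frac{F}{1-q}\Bigr],
\]
where $F$ is a series in the $\zeta_\iota$ whose coefficients are Laurent polynomials in $q$.

At $\Lambda=1$ the series $U\cdot1$ is of this form. The indices are $\iota=(i,m)$, the variables are $\zeta_\iota=z_i^m$, and the matrix is $(\alpha_i^\vee,\alpha_j^\vee)\min(m/d_i,m'/d_j)$. Only finitely many indices matter at a given order. So $(1-q)\varphi_j$ is a Laurent polynomial.

Both $H_\infty$ and $S$ are power series in $q$ and $p$, symmetric in these two variables. By (\ref{Hinf}) and (\ref{S}), $\varphi_j$ is regular at $q=0$ and at $q=\infty$. Thus
\[
\varphi_j=A_j+A_j'\,\frac q{1-q}
\]
with constants $A_j,A_j'$. The series $\varphi$ is symmetric and vanishes at $p=0$. Comparing the coefficients of $p^j$ and $q^j$ gives $A_j=0$. Comparing those of $qp^j$ and $q^jp$ gives $A_j'=A_1'$. Then (\ref{S}) becomes
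\[
S=\PE\Bigl[\frac{qp+A_1'\,p}{(1-q)(1-p)}\Bigr],
\]
which is symmetric only if $A_1'=0$. So $\varphi=0$, and (\ref{sum}) holds as an identity of power series.

For convergence, note that all terms of (\ref{J}) have non-negative coefficients. By (\ref{lim}), each weight multiplicity of $H_k$ is at most the corresponding one of $H_\infty b/(q;q)_\infty^r$. This product converges absolutely for $|q|,|p|<1$ and unitary $t$. Hence $H_k\to H_\infty$ uniformly on the compact group, and $Z$ converges for $|\Lambda|<1$. This proves Theorem 3.

\head{Remark.} In the simply-laced case the value of $U\cdot1$ at $\Lambda=1$ also follows from Hua's formula for Kac polynomials \cite{Hua}. The limit (\ref{Hinf}) agrees with the low order expansion found in \cite{CFHM}.

\subsection{The superconformal index}

The index of the pure five dimensional theory \cite{KKL} is
\[
I(\Lambda)=\int_Gdg\;\PE\Bigl[-\frac{(q+p)\chi}{(1-q)(1-p)}\Bigr]\,Z(\Lambda;q,p)\,Z\bigl((qp)^h/\Lambda;q,p\bigr),
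\]
with instanton fugacity $\Lambda(qp)^{-h/2}$. It converges for $|qp|^h<|\Lambda|<1$.

As $\Lambda\to1$ from below, $(1-\Lambda)Z(\Lambda)\to H_\infty$ uniformly. The term of (\ref{Hinf}) containing $\chi$ turns the weight of $I$ into the weight of (\ref{sum}). Therefore, for every $G$,
\begin{equation}
\lim_{\Lambda\to1^-}(1-\Lambda)\,I(\Lambda)=\prod_{(i,j)\ne(0,0)}\frac1{1-q^ip^j}\ \prod_{i,j\ge1}\frac1{1-q^ip^j}.
\end{equation}
The same limit is obtained from $\PE[(\Lambda+qp/\Lambda)/((1-q)(1-p))]$, the index of one free hypermultiplet. This is what one expects if the Higgs branch at infinite coupling is $\bC^2/\bZ_h$, as proposed in \cite{CFHM2}, and no other massless fields remain on it.

\section{Instanton corrections}\label{check}

\subsection{Four dimensional limit}

Put $q=e^{-L\ve_1}$, $p=e^{-L\ve_2}$, $t^\alpha=e^{-L(\alpha,a)}$, and let $Z_k=\lim_{L\to0}L^{2kh}H_k$. Each $a_\beta$ has $2h-2$ factors. By induction the coefficients of $P_k$ are $O(L^{-2kh})$, and the $n$-th term on the right of (\ref{rec}) is $O(L^{n-2kh})$. Since $1-\sigma$ is of order $L$, only $n=1$ survives. We obtain
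\begin{equation}\label{4d}
Z_k=\sum_{\beta_1,\dots,\beta_k\in\Delta_l\cup\{0\}}\ \prod_{j=1}^k
\frac{\mathcal A_{\beta_j}(a-\ve_1\gamma_{j-1})}{\ve_1\bigl(j\ve_2+\frac12\ve_1(\gamma_j,\gamma_j)-(\gamma_j,a)\bigr)},
\end{equation}
where $\gamma_j=\beta_1+\dots+\beta_j$ and
\[
\mathcal A_\beta(a)=\frac1{(\beta,a)-\ve_1}\prod_{(\alpha,\beta)>0}\frac1{(\alpha,a)},\qquad
\mathcal A_0=-\sum_{\beta\in\Delta_l}\mathcal A_\beta .
\]
This formula takes the place of the contour integrals of \cite{NS}, and it applies to the exceptional groups as it stands.

\subsection{Consistency check}

\head{One instanton.} For $m\ge0$ we have
\[
a_\beta(q^mt^{-m\beta}-1)=\sum_{j=1}^mq^jt^{-j\beta}\prod_{(\alpha,\beta)>0}(1-t^\alpha)^{-1}.
\]
The Weyl character formula then gives $M_m\cdot1=\sum_{j=0}^mq^j\chi_{j\theta}$. So (\ref{prod}) yields
\[
H_1=\frac1{(1-q)(1-p)}\sum_{j\ge0}(qp)^j\chi_{j\theta},
\]
in agreement with \cite{BHM,KMST}.

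\head{Two instantons.} For $SU(2)$, with $\ve=\ve_1+\ve_2$ and $A=(\theta,a)$, the known answer \cite{N} is
\[
Z_2=\frac{8\ve^2+\ve_1\ve_2-2A^2}{\ve_1^2\ve_2^2(\ve^2-A^2)\bigl((\ve+\ve_1)^2-A^2\bigr)\bigl((\ve+\ve_2)^2-A^2\bigr)}.
\]
At $\ve_1=1$, $\ve_2=2$, $A=7$ it equals $1/5280$. The terms of (\ref{4d}) with $\beta_1=\theta,0,-\theta$ give
\[
-\frac1{168}\cdot\frac1{24}+\frac1{48}\cdot\frac1{48}+\frac1{560}\cdot\frac1{528}=\frac1{5280}.
\]

\head{The sum rule.} The term $k=0$ of (\ref{sum}) is the Euler characteristic of the relative cohomology $H^*(\mathfrak g[u,v],\mathfrak g)$. It counts, with signs, the invariants in the exterior algebra on copies of $\mathfrak g$ labelled by non-constant monomials.

For $SU(2)$, the invariants with two, three and four factors contribute $3-3+1=1$ at order $q^2p^2$, and $5-6+2=1$ at order $q^3p^2$. The one-instanton term adds $1$ at each of these orders. On the right hand side both coefficients are $2$. The deficit of the $k=0$ term at order $(qp)^2$ reflects the classical vanishing of the square of the glueball operator \cite{CDSW}, and the instanton compensates for it.

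\section{Conclusions}

We have expressed the five dimensional instanton partition function of every simple group through one Macdonald operator and its images under $\sigma$. The adjoint of $M_m$ is $M_{-m}$, and this makes the whole series summable under the integral over the group, as in (\ref{bil}) and (\ref{sum}).

We have treated only the pure theory, with no Chern-Simons term, and we have not rederived the Seiberg-Witten curves. The sum rule is an equality of Euler characteristics. It would be interesting to find a complex, built from the cochains of $\mathfrak g[u,v]$ and the local cohomology of the spaces $X_k$, whose cohomology accounts for its right hand side.

\appendix

\section{Functions on the zastava space}\label{app}

Here we prove the lemma of section \ref{trace}. By (Y1) and (Y2), a symmetric expression $\sum f_{\mathbf m}(w)y^{\mathbf m}$ is regular on $Y^\nu$ if and only if two conditions hold. The $f_{\mathbf m}$ must have no poles away from the diagonals $w_a=w_b$. At the generic point of each diagonal the expression must lie in the ring of (Y3), with the remaining coordinates treated as parameters.

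\subsubsection*{Part (a)}

For points of different colours, (Y3) says directly that $f_{\mathbf m}/c_{\mathbf m}$ has no pole at $w_a=w_b$.

Let $a,b$ have the same colour, with $m_a\ge m_b$, and put $\epsilon=w_a-w_b$. Keep only the terms of $f$ with the same $m_a+m_b$ and the same remaining exponents as $\mathbf m$. By homogeneity their sum is regular along the diagonal. Since $\mathbf m$ is maximal, this sum is $(\epsilon^2y_ay_b)^{m_b}$ times a homogeneous polynomial in $y_a,y_b$, whose coefficients may a priori have poles at $\epsilon=0$.

In the polynomial ring generated by $w_a$, $w_b$, $y_a+y_b$ and $\epsilon y_a$, the element $\epsilon^2y_ay_b$ is coprime to $\epsilon$. So our homogeneous polynomial is a polynomial in $y_a+y_b$ and $\epsilon y_a$ with regular coefficients. Hence $f_{\mathbf m}$ is divisible by $\epsilon^{2m_b}$, which is the power of $\epsilon$ in $c_{\mathbf m}$.

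Thus $f_{\mathbf m}/c_{\mathbf m}$ has no poles. It is invariant under the stabilizer of $\mathbf m$ because $f$ is symmetric.

\subsubsection*{Part (b)}

Call a point long or short according to its root. For a set $K$ of points of the same length put
\[
[K]=\prod_{a\in K}y_a\prod_{a<b\in K}(w_a-w_b)^{(\alpha_a^\vee,\alpha_b)} .
\]
Suppose first that all $\tau_a\le1$. Let $K_0$ be the set of long points with $m_a=1$. For $j=1,\dots,d$ let $K_j$ be the set of short points with $m_a\ge j$. Define
\begin{equation}\label{gen}
f=\sum_{K\sim K_0}g_0(K)\,[K]\ \prod_{j=1}^d\Bigl(\sum_{K'\sim K_j}g_j(K')\,[K']\prod_{a\in K,\,b\in K'}(w_a-w_b)^{(\alpha_a^\vee,\alpha_b)}\Bigr).
\end{equation}
Here $\sim$ means equality of the number of points in each colour. Each $g_j$ is a polynomial in the $w$'s of its argument, symmetric in each colour. In the simply-laced case the product over $j$ is absent.

We check regularity on each kind of diagonal. For two short points it suffices to check each bracket. For two long points we check the outer sum.
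\begin{itemize}
\item Let $a,b$ have the same length and different colours. Then every term is regular by (Y3).
\item Let $a,b$ have the same colour. A term containing both has the regular factor $\epsilon^2y_ay_b$. The terms containing exactly one pair up into $y_a\phi(w_a,w_b)+y_b\phi(w_b,w_a)$, with $\phi$ regular on this diagonal. This is a regular combination of $y_a+y_b$ and $\epsilon y_a$.
\item Let $a$ be long and $b$ short. A term with $y_a^{l}y_b^{l'}$ has $l\le1$ and $l'\le d$, and it contains $w_a-w_b$ to at least the power $(\alpha_a^\vee,\alpha_b)\,ll'$. This equals $(\alpha_a^\vee,\alpha_b^\vee)\min(l,l'/d)$, as (Y3) requires.
\end{itemize}
So $f$ is regular. The monomial $y^{\mathbf m}$ arises only from the choice $K=K_0$, $K'=K_j$, and its coefficient is $\pm c_{\mathbf m}\prod_jg_j(K_j)$. All other dominant fluxes are lower and non-negative.

For general $\mathbf m\ge0$ write $\mathbf m=\sum_{n\ge0}\mathbf m^{(n)}$, where $\tau_a^{(n)}=\min(\max(\tau_a-n,0),1)$. Then $c_{\mathbf m}=\prod_nc_{\mathbf m^{(n)}}$. Multiply the functions (\ref{gen}) for all the $\mathbf m^{(n)}$, and multiply by an arbitrary symmetric polynomial in all the $w_a$.

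The leading coefficients so obtained are $c_{\mathbf m}$ times products of symmetric polynomials in the nested sets $\{a\text{ of colour }i:\ m_a\ge l\}$. The power sums of each block of $\mathbf m$ are differences of power sums of these sets. So the products span all polynomials invariant under the stabilizer of $\mathbf m$. This proves (b).

\end{document}
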